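\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sfL}{\mathsf{L}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfU}{\mathsf{U}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\sfY}{\mathsf{Y}}
\newcommand{\sfr}{\mathsf{r}}
\newcommand{\QM}{\mathrm{QM}}
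\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Mirror symmetry for the spaces of states of the 3d A-model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove three-dimensional mirror symmetry for spaces of states on a Riemann surface of any genus. Consider a quiver gauge theory with isolated vacua whose resolved Coulomb branch is smooth. We show that the vanishing cycle cohomology of quasimaps to the Higgs branch is pure and is isomorphic, with all its gradings, to the Rozansky--Witten space of states of the Coulomb branch. In genus zero neither assumption is needed, and the space of states is computed by the monopole formula.
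\end{abstract}
\maketitle

\section*{Introduction}

\subsection*{The 3d A-model and its mirror}

Safronov and Williams \cite{SW} propose that the space of states of an A-twisted supersymmetric theory is the cohomology of the perverse sheaf $P$ of \cite{BBDJS} on a $(-1)$-shifted symplectic moduli space. One of their examples is the 3d A-model. Take the gauge theory with group $G$ and matter $N\oplus N^*$, and a curve $\Sigma$ of genus $g$. The moduli space is then $\T^*[-1]\sfY$, where $\sfY$ parametrizes $G$-bundles $E$ with a section of $N_E\otimes K_\Sigma^{1/2}$ (see also \cite{Nak}).

The theory has two kinds of parameters. A Fayet--Iliopoulos parameter $\theta$ resolves the Higgs branch to a smooth variety $X$ and selects the open subspace $\QM\subset \T^*[-1]\sfY$ of quasimaps to $X$. A mass $m$ is a $\Gm$-action on $N$, and it selects the attracting locus $\QM^+\subset \QM$. We may also twist $N$, using $m$, by a line bundle $\cL$ of degree $k$. The resulting space of states is
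\[\cH(\Sigma,\cL)=\rH^\bullet_c(\QM^+,P).\]

Mirror symmetry \cite{IS} predicts that this is also the space of states of Rozansky--Witten theory \cite{RW} with target the Coulomb branch; see \cite{Gai,BFK}. The Coulomb branch was defined by Braverman, Finkelberg and Nakajima \cite{BFN} through a convolution algebra. On this side the parameters exchange roles: $m$ gives a partial resolution $X^!$ with a line bundle $\cO(1)$, and $\theta$ gives an attracting locus $X^!_+\subset X^!$. So the prediction compares constructible cohomology of singular moduli spaces attached to $\Sigma$ with coherent cohomology of a single variety, whose definition involves neither $\Sigma$ nor $X$.

\subsection*{Spaces of states and Coulomb branches}

In this paper we prove the prediction at the level of graded vector spaces. We work with a class of theories (Definition \ref{def:admissible}) which contains the gauge theories of arbitrary framed quivers, loops allowed, and the unimodular abelian theories. Let $r$ be the rank of $G$.

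Suppose the vacua are isolated, which for these theories means that $m$ has finitely many fixed points on $X$. Suppose also that $X^!$ is smooth, as the Rozansky--Witten side requires. Our main result (Theorem \ref{thm:main}) is that $\cH(\Sigma,\cL)$ is pure and that
\[\cH(\Sigma,\cL)\otimes\C\cong \rH^r_{X^!_+}\big(X^!,(\wedge^\bullet\Omega^1)^{\otimes g}\otimes\cO(k)\big)\]
for every $g$ and $k$. The degree of a quasimap matches the topological charge on the Coulomb branch, and the Hodge bigrading matches the form degree and the $R$-charge. We also determine the rational Hodge structure. Each vacuum contributes the cohomology of a product of $r$ symmetric powers of $\Sigma$, and the degrees are read off from the tangent space to $X^!$ at a corresponding fixed point. The isomorphisms come from purity and an identity of characters. We do not claim that they are canonical or that they respect module structures.

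In genus zero we need neither isolated vacua nor smoothness. We show (Theorem \ref{thm:sphere}) that $\cH(\PP^1,\cO(k))$ is always pure and Tate, with character given by the equivariant Euler characteristic of $\cO(k)$ on $X^!$. This covers Nakajima quiver varieties of arbitrary quivers.

The closest earlier work is that of Bullimore, Ferrari and Kim \cite{BFK}. They compute such spaces of states by physical methods, for a class of theories whose fixed loci are products of symmetric powers, and they test mirror symmetry. For a nonabelian vacuum the fixed loci are in general singular and have no such description. McBreen, Sheshmani and Yau \cite{MSY} treat hypertoric varieties in genus zero. Nakajima \cite{Nak} derived the monopole formula of \cite{CHZ} from the whole stack $\sfY$ for $\PP^1$, with no stability condition. Closset and Kim \cite{CK} observed that the genus zero twisted index gives the Hilbert series of the Coulomb branch. The idea that quasimaps to a vacuum see the tangent space of the mirror appears in \cite{DS} for $K$-theoretic vertex functions. Coulomb branch algebras and the cohomology of quasimaps are related in \cite{HKW,BT}.

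\subsection*{Theta series and the monopole formula}

The proof does not use a geometric model of $X^!$. We first localize $P$ with respect to a $\Gm$-action for which the potential has weight one. This proves purity and writes the contribution of each vacuum as an Euler product over $\Sigma$. So it is enough to identify each contribution for $\Sigma=\PP^1$.

To do so we count points. The number of points of $\sfY$ over a given bundle is a theta series, and its integral over all bundles is formally the monopole formula. We expand the theta series into Fourier coefficients by a sequence of Poisson summations governed by a variation of GIT. The stable terms count quasimaps. The remaining terms are killed by Hecke operators, a device borrowed from the regularized Siegel--Weil formula \cite{KR,Ich}. Finally, a degeneration of $X^!$ identifies the monopole formula of each vacuum with the local character of $X^!$ at one fixed point.

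\subsection*{Examples}

For suitable masses the main theorem applies to the following theories.
\begin{itemize}
\item \textbf{Abelian theories}. Here $X$ and $X^!$ are Gale dual hypertoric varieties \cite{BFN}.
\item \textbf{Quivers of finite or affine type $A$}. Here $X^!$ is a bow variety \cite{NT,BFNline}.
\item \textbf{$ADE$ quivers with minuscule framing}. Here $X^!$ is the convolution resolution of a generalized slice in the affine Grassmannian \cite{BFNring}.
\item \textbf{The ADHM quiver}. Both $X$ and $X^!$ are $\mathrm{Hilb}^n(\C^2)$ \cite{BFNline}. Quasimaps are stable pairs on a local curve, so $\cH$ is a categorified Donaldson--Thomas invariant (Example \ref{ex:ADHM}).
\end{itemize}

\subsection*{Organization of the paper}

Section \ref{sect:vanishing} contains the localization formula for vanishing cycles. In Section \ref{sect:Amodel} we define the space of states, prove its purity and write it as a sum over vacua. Section \ref{sect:genuszero} treats genus zero, and Section \ref{sect:Coulomb} computes local characters of Coulomb branches. The two sides are compared in Section \ref{sect:mirror}.

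\section{Vanishing cycles and torus actions}\label{sect:vanishing}

In this section we compute the hyperbolic localization of the vanishing cycles of a function of weight one. We work over $\C$.

\subsection{Conventions}

Let $\bL=\Q(-1)[-2]$, and adjoin a formal square root $\bL^{1/2}$ of degree $1$ and Hodge type $(\frac12,\frac12)$. Classes are taken in the Grothendieck ring of graded polarizable mixed Hodge structures, extended by a square root of $q=[\bL]$. We put $[H\otimes\bL^{j/2}]=q^{j/2}[H]$, and $[Y]=[\rH^\bullet_c(Y)]$ for a variety $Y$. A complex is \defterm{pure} if its $i$th cohomology has weight $i$. The cohomology of a pure complex $H\otimes\bL^{j/2}$ is determined by its class.

We write $\Exp$ for the plethystic exponential, with $q^{1/2}$ and all formal variables of rank one, and $\Log$ for its inverse. Thus $\Exp([\Sigma]b)=\sum_n[\Sym^n\Sigma]b^n$ for a monomial $b$.

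\subsection{Hyperbolic localization}

Let $U$ be a smooth quasi-separated algebraic space of finite type with a $\Gm$-action. Let $U^0$ be the fixed locus and $U^\pm$ the attractor and repeller, with maps $i^\pm\colon U^\pm\to U$ and $p^\pm\colon U^\pm\to U^0$. The fibers of $p^\pm$ are affine spaces, of dimension $d^\pm$. Put $\Hyp^\pm=p^\pm_!(i^\pm)^*$. Braden's theorem \cite{Bra,Ric} says that Verdier duality exchanges $\Hyp^+$ and $\Hyp^-$ on monodromic complexes. The comparison map is built from adjunctions, so it lifts to mixed Hodge modules (see \cite{Tub} for these on algebraic spaces).

For a function $f$ on $U$ let $\psi$ be the nearby cycles of $\Q_U$. Define $\varphi$ by the triangle $\varphi\to\Q_{f^{-1}(0)}\to\psi$. We have $\varphi=\varphi_1\oplus\varphi_{\neq1}$ according to the eigenvalues of monodromy. The Hodge module $\varphi_1\otimes\bL^{-\dim U/2}$ is self-dual, and so is the perverse sheaf $\varphi_{\ne 1}[\dim U]$.

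The next statement is related to dimensional reduction \cite{BBS,Kin}, but it allows weights of both signs.

\begin{prop}\label{prop:weightone}
Suppose $f(\tau u)=\tau f(u)$ for $\tau\in\Gm$. Let $Z$ be the critical locus of $f$ and $Z^0=Z\cap U^0$. Then
\[\Hyp^+\varphi_1\cong\Q_{Z^0}\otimes\bL^{d^+},\qquad \Hyp^+\varphi_{\neq1}=0.\]
\end{prop}
\begin{proof}
Functions on $U^-$ have nonpositive weights, so $f$ vanishes on $U^-$. On a fiber of $p^+$ the coordinates have positive weights, so $f$ is linear there. Hence $f$ also vanishes on $(p^+)^{-1}(Z^0)$.

Let $e\colon Z^0\to U^0$ and $j\colon \{f\neq0\}\to U$ be the inclusions. Let $\mathcal K$ be the pullback under $f$ of a rank one complex local system of finite order on $\C^\times$. By the previous paragraph $e^*\Hyp^+j_!\mathcal K^\vee=0$. Braden's theorem gives $e^!\Hyp^-j_*\mathcal K=0$.

The functor $\Hyp^-$ depends only on the restriction to $f^{-1}(0)$. There $j_*\mathcal K$ is the fiber of $\mathsf{T}-\zeta$ acting on $\psi\otimes\C$, where $\mathsf T$ is the monodromy and $\zeta$ is the root of unity corresponding to $\mathcal K$. So $\mathsf T-\zeta$ is invertible on $e^!\Hyp^-\psi\otimes\C$ for every root of unity $\zeta$. Since $\mathsf T$ is quasi-unipotent, $e^!\Hyp^-\psi=0$.

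The complex $\Hyp^-\varphi$ is supported on $Z^0$. It follows that $\Hyp^-\varphi_{\neq1}=0$ and $\Hyp^-\varphi_1\cong e_*e^!\Hyp^-\Q_U$. Dualizing, we get $\Hyp^+\varphi_{\ne1}=0$ and $\Hyp^+\varphi_1\cong e_*e^*\Hyp^+\Q_U=\Q_{Z^0}\otimes\bL^{d^+}$.
\end{proof}

\section{The gauged 3d A-model}\label{sect:Amodel}

In this section we define the space of states and express its class as a sum over vacua.

\subsection{Gauge theories}

Consider the following data:
\begin{itemize}
\item A product $G$ of general linear groups, of rank $r\geq1$, with maximal torus $T$ and Weyl group $W$. Let $\Lambda$ be the cocharacter lattice and $\Lambda^+$ the set of dominant cocharacters.
\item A representation $N$ of $G\times\Gm$. The action $m$ of the second factor is the \defterm{mass}.
\item A character $\theta$ of $G$.
\end{itemize}
We write $w$ for weights of $N$, counted with multiplicity, and $\alpha$ for roots. Let $\Psi$ be the set of nonzero $T$-weights of $N\oplus\g$.

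\begin{defn}\label{def:admissible}
The theory is \defterm{admissible} if $\Psi$ spans $\Lambda^*_\Q$, every basis of $\Lambda^*_\Q$ contained in $\Psi$ is a basis of $\Lambda^*$, and $\theta$ lies on no hyperplane spanned by elements of $\Psi$.
\end{defn}

All theories below are admissible. Let $M=N\oplus N^*$, with moment map $\mu\colon M\to\g^*$. A point $x\in M$ is semistable if some semi-invariant of weight $\theta^n$, $n>0$, is nonzero at $x$. The weights occurring in a semistable point have $\theta$ in their span, so they generate $\Lambda^*$. Hence no nontrivial semisimple element fixes a semistable point. Closed orbits in $M^{ss}$ have reductive stabilizers, so $G$ acts freely on $M^{ss}$. The \defterm{Higgs branch} is the smooth variety $X=\mu^{-1}(0)^{ss}/G$.

For $\sigma\in\Lambda$ let $G_\sigma$ be its centralizer and $N_\sigma\subset N$ the subspace fixed by the cocharacter $(\sigma,1)$ of $G\times\Gm$. We call $\sigma$ a \defterm{vertex} if the weights of $N_\sigma\oplus\g_\sigma$ span $\Lambda^*_\Q$. There are finitely many vertices. For each of them $(G_\sigma,N_\sigma,\theta)$ is an admissible theory with trivial mass. Let $X_\sigma$ be its Higgs branch.

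A point of $N_\sigma\oplus N_\sigma^*$ is $G$-semistable if, and only if, it is $G_\sigma$-semistable. Indeed, the optimal destabilizing parabolic of an unstable point is normalized by $\sigma$, so it contains $\sigma$. The same argument applies to the fixed subspaces of other tori used below. It follows that the fixed locus $X^m$ is the disjoint union of the $X_\sigma$ over dominant vertices.

\begin{defn}
The theory has \defterm{isolated vacua} if every $X_\sigma$ has at most one point.
\end{defn}

\begin{example}
Take a quiver with dimension vector $v$ and a framing which meets every connected component of the support of $v$. Let $m$ scale the edges and framing vectors. Up to sign, the elements of $\Psi$ have the form $e_a$ or $e_a-e_b$. So the theory is admissible as soon as $\theta\cdot v'\neq0$ for all $0<v'\leq v$. Each $X_\sigma$ is again a quiver variety, so it is connected or empty \cite{CB}. Thus the vacua are isolated if, and only if, $X^m$ is finite. The same holds for admissible abelian theories, since hypertoric varieties are connected.
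\end{example}

\subsection{Quasimaps}

Fix a smooth connected projective curve $\Sigma$ of genus $g$, a square root $K^{1/2}$ of its canonical bundle, and a line bundle $\cL$ of degree $k$. For a $G$-bundle $E$ let $N_E$ and $M_E$ be the bundles associated with $(E,\cL)$. The degree $d\in\pi_1(G)$ of $E$ is normalized so that a character $\eta$ gives a line bundle of degree $\eta(d)$.

Let $\sfY$ be the derived stack of pairs $(E,v)$ with $v\in\rH^0(N_E\otimes K^{1/2})$. By Serre duality the points of $\T^*[-1]\sfY$ are pairs $(E,x)$ with $x\in\rH^0(M_E\otimes K^{1/2})$ and $\mu(x)=0$. Let $\QM=\bigsqcup_d\QM_d$ be the open part of the classical truncation on which $x$ is generically semistable. Each $\QM_d$ is an algebraic space, proper over the affine scheme $B$ of sections of the associated bundle with fiber $\Spec\C[M]^G$ \cite{CKM,Kim}.

Let $\varrho$ be the $\Gm$-action scaling $N^*$. Together $\varrho$ and $m$ give an action of $\bT=\Gm^2$ on $\QM$.

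\begin{lm}\label{lm:bounded}
For each $C$, the bundles $E$ with $\theta(\deg E)\leq C$ which admit a generically semistable section of $M_E\otimes K^{1/2}$ form a bounded family. Each $\QM_d$ is quasi-projective with a $\bT$-equivariant ample line bundle.
\end{lm}
\begin{proof}
Let $V$ be the sum of the trivial representation, the standard representations of the factors of $G$, and their duals. For suitable $n>0$, finitely many covariants $M\to V\otimes\theta^n$ span $V\otimes\theta^n$ at every semistable point. Choose them homogeneous for $\bT$ and for scaling. We may include enough semi-invariants so that, together with the invariants, they embed $M^{ss}/G$.

Evaluating the covariants on $x$ gives a generically surjective map $\mathcal W\to(V\otimes\theta^n)_E$ from a fixed bundle $\mathcal W$. Its dual is a point of a Quot scheme of $\mathcal W^\vee$, whose Hilbert polynomial depends only on $\theta(\deg E)$. This bounds $\theta(\deg E)$ from below and proves the first claim.

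The resulting map $\QM_d\to\mathrm{Quot}\times B$ is proper and equivariant. It is also injective. Indeed, the image determines $(E,x)$ at the generic point of $\Sigma$, and then the subsheaf of $\mathcal W^\vee$ determines $E$. So the map is finite, which proves the second claim.
\end{proof}

We will use a global critical chart for $\QM_d$. Over a quasi-compact open substack of the stack of $G$-bundles choose an effective divisor $D$ with $\rH^1(N_E\otimes K^{1/2}(D))=0$. Let $\partial\colon\cV^0\to\cV^1$ be the restriction to $D$ of sections of $N_E\otimes K^{1/2}(D)$. Then $\T^*[-1]\sfY$ is the derived critical locus of
\[f(E,v,\xi)=\langle\xi,\partial v\rangle\]
on the smooth stack $\cV^0\oplus(\cV^1)^*$. This function has weight one for $\varrho$ and weight zero for $m$.

On this stack finite stabilizers are trivial. Indeed, a nontrivial automorphism of finite order reduces $E$ to the centralizer of some $s\in T$, $s\ne1$. By admissibility, the common kernel of the elements of $\Psi$ which kill $s$ is a torus containing $s$. This torus acts on $E$ and fixes $(v,\xi)$. Thus the locus of trivial stabilizers is open. Removing the critical points outside $\QM_d$, we obtain a smooth $\bT$-invariant algebraic space $U$ in which the critical locus is $\QM_d$.

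The sheaf $P=\varphi\otimes\bL^{-\dim U/2}$ is the restriction of the perverse sheaf attached to the canonical orientation of $\T^*[-1]\sfY$ \cite{BBDJS,Kin}.

\begin{defn}
Let $\QM^+_d\subset\QM_d$ be the locus of points which have a limit under $m(\tau)$ as $\tau\to0$. The \defterm{space of states} and its \defterm{partition function} are
\[\cH(\Sigma,\cL)=\bigoplus_d\cH_d,\qquad \cH_d=\rH^\bullet_c(\QM_d^+,P),\qquad Z(\Sigma,\cL)=\sum_d[\cH_d]\,t^d.\]
\end{defn}

In the cases we consider, $\varphi_{\neq1}$ will contribute nothing, so $\cH_d$ is an ordinary mixed Hodge structure up to a power of $\bL^{1/2}$. By Lemma \ref{lm:bounded}, the series $Z$ has finitely many terms with $\theta(d)\leq C$. Rational functions will always be expanded in the ring of such series.

\subsection{Localization}

Suppose first that the mass is trivial. For $\nu\in\Lambda_\Q$ and $I\subset\R$ write $N^I$ and $\g^I$ for the sums of the $\nu$-weight spaces with weight in $I$. The subspace of $M$ fixed by $\nu+\varrho$ is
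\[M^\nu=N^{0}\oplus(N^{1})^*.\]
For $\nu\in\Lambda$ and $\lambda\in\pi_1(G_\nu)$ let $Q_\nu^\lambda$ be the space of $G_\nu$-bundles $E$ of degree $\lambda$ with a generically semistable section $x$ of $M^\nu_E\otimes K^{1/2}$ such that $\mu(x)=0$. Put
\begin{equation}\label{eq:index}
\iota_\nu(\lambda)=\chi(N_E^{>0}\otimes K^{1/2})-\chi(N_E^{\leq0}\otimes K^{1/2})-\chi(\g_E^{>0})+\chi(\g_E^{\leq0}).
\end{equation}
By Riemann--Roch this is linear in $(\lambda,1-g)$. Define
\begin{equation}\label{eq:Zfix}
Z^{\mathrm{fix}}(\Sigma)=\sum_{\nu\in\Lambda^+}\sum_\lambda q^{\iota_\nu(\lambda)/2}\,[Q_\nu^\lambda]\,t^\lambda,
\end{equation}
where $t^\lambda$ depends only on the image of $\lambda$ in $\pi_1(G)$.

Now allow any mass. For a vertex $\sigma$ let $Z_\sigma(\Sigma)$ be the series \eqref{eq:Zfix} of the theory $(G_\sigma,N_\sigma,\theta)$. It is zero if $X_\sigma$ is empty. For $(\lambda,k)\in\Lambda\times\Z$ put
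\begin{align*}
\Delta(\lambda,k)&=\frac12\sum_w|w(\lambda,k)|-\frac12\sum_\alpha|\alpha(\lambda)|,\\
\ell_\sigma(\lambda,k)&=\frac12\sum_w\sgn(w(\sigma,1))\,w(\lambda,k)-\frac12\sum_\alpha\sgn(\alpha(\sigma))\,\alpha(\lambda),
\end{align*}
with $\sgn(0)=0$. The linear function $\ell_\sigma$ descends to $\pi_1(G_\sigma)\times\Z$. Let $S_\sigma$ be the substitution $t^\lambda\mapsto q^{\ell_\sigma(\lambda,0)}t^\lambda$ followed by the map $\pi_1(G_\sigma)\to\pi_1(G)$. Let $\sfL_\sigma=q^{\Delta(\sigma,1)}t^\sigma$.

\begin{prop}\label{prop:localization}
Suppose that $g=0$ or that the vacua are isolated. Then $\cH(\Sigma,\cL)$ is pure, and
\[Z(\Sigma,\cL)=\sum_\sigma\sfL_\sigma^k\,S_\sigma Z_\sigma(\Sigma),\]
where $\sigma$ runs over dominant vertices.
\end{prop}
\begin{proof}
We first check that $\QM_d^m$ lies over $0\in B$, so that it is proper. If $X^m$ is finite, it is fixed by scaling and lies over the origin of $\Spec\C[M]^G$. If $g=0$, only invariants of $m$-weight zero can be nonzero on a fixed quasimap, and those of positive degree give sections of negative line bundles.

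Embed $\QM_d$ equivariantly in a projective space and take $n\gg0$. The fixed locus of $\varrho\pm nm$ is $\QM_d^\bT$. The limit under $\varrho\pm nm$ is the limit under $\pm m$ followed by the limit under $\varrho$. Let $C$ be a connected component of $\QM_d^m$, with attracting and repelling sets $C^\pm$ for $m$. Since $C$ is proper, $C^\pm$ has a filtration by closed subsets whose strata are the attracting sets for $\varrho\pm nm$ of the components $Y$ of $C^\bT$.

The function $f$ has weight one for $\varrho\pm nm$. By Proposition \ref{prop:weightone}, $\varphi_{\neq 1}$ has no compactly supported cohomology on these strata, and $\rH_c^\bullet(C^\pm,P)$ is an iterated extension of the complexes
\begin{equation}\label{eq:pieces}
\rH_c^\bullet(Y)\otimes\bL^{d^+-\dim U/2}.
\end{equation}
So $\rH^i_c(C^\pm,P)$ has weights at most $i$. By Braden's theorem for $m$ and the properness of $C$, the complexes $\rH_c^\bullet(C^+,P)$ and $\rH^\bullet_c(C^-,P)$ are dual. Hence both are pure. The sets $C^+$ filter $\QM_d^+$, so $\cH_d$ is pure. Its class is the sum of the classes \eqref{eq:pieces} for $\varrho+nm$.

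Quasimaps have no automorphisms. So for a $\bT$-fixed quasimap the action is compensated by a unique homomorphism $\bT\to\Aut(E)$. It is given by a pair $(\nu,\sigma)\in\Lambda^2$, which we choose with $\sigma$ dominant and $\nu$ dominant for $G_\sigma$. Twisting by $\sigma(\cL)$ identifies the corresponding fixed locus in degree $\lambda+k\sigma$ with the space $Q_\nu^\lambda$ of the theory $(G_\sigma,N_\sigma,\theta)$.

It remains to compute $2d^+-\dim U$. This is the sum of $\epsilon(j)$ over the weights $j$ of the tangent space to $U$, where $\epsilon(j)=1$ for $j>0$ and $\epsilon(j)=-1$ for $j\leq0$. A weight $j$ of $\cV^1$ gives the weight $1-j$ in $(\cV^1)^*$, and $\epsilon(1-j)=-\epsilon(j)$. So we may replace the tangent space by the virtual representation $\R\Gamma(N_E\otimes K^{1/2})-\R\Gamma(\g_E)$.

The summands $N_\sigma$ and $\g_\sigma$ contribute $\iota_\nu(\lambda)$. On the others $\epsilon$ is the sign of the $(\sigma,1)$-weight. By Riemann--Roch they contribute
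\[2\ell_\sigma(\lambda+k\sigma,k)=2\ell_\sigma(\lambda,0)+2k\Delta(\sigma,1),\]
since the terms $1-g$ cancel between opposite roots.
\end{proof}

\subsection{Isolated vacua}

\begin{prop}\label{prop:Euler}
Suppose $X_\sigma$ is a point. There are a monomial $c_\sigma$ and a series $V_\sigma$ with terms of positive $\theta$-degree, both independent of $\Sigma$, such that
\[Z_\sigma(\Sigma)=c_\sigma^{1-g}\Exp([\Sigma]V_\sigma).\]
\end{prop}
\begin{proof}
We drop $\sigma$ from the notation. Then $\mu^{-1}(0)^{ss}=Gx_0$ is a free orbit, and it is preserved by the torus scaling $N$ and $N^*$ separately. So there are commuting cocharacters $\nu,\kappa$ of $G$ with $x_0\in M^\nu$ and $\kappa(\tau)x_0=\tau^{-1}x_0$. We may take $\nu$ dominant, and it is the only cocharacter contributing to \eqref{eq:Zfix}.

Let $E_0=\kappa(K^{1/2})$, a $G_\nu$-bundle of degree $(g-1)\kappa$. The point $x_0$ defines an everywhere semistable section of $M^\nu_{E_0}\otimes K^{1/2}$. Every $\varrho$-fixed quasimap is uniquely isomorphic to $(E_0,x_0)$ at the generic point. So it is the same as a modification of the $G_\nu$-bundle $E_0$ at finitely many points under which $x_0$ stays regular.

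Let $Y^\lambda$ be the space of such modifications at a single point which change the degree by $\lambda$. It is the locus $\{h: h^{-1}x_0\in M[\![z]\!]\}$ in a component of the affine Grassmannian of $G_\nu$. A semi-invariant which is nonzero at $x_0$ acquires a zero under every nontrivial modification, so such a modification has $\theta(\lambda)>0$. By Lemma \ref{lm:bounded}, the modifications with $\theta(\lambda)\leq C$ form a space of finite type.

Using \'etale coordinates and local trivializations of $K^{1/2}$, we see that the $Y^\lambda$ form Zariski locally trivial families over $\Sigma$. Stratifying by the points of modification gives, as in \cite{GLM},
\[\sum_\lambda[Q_\nu^{(g-1)\kappa+\lambda}]\,s^\lambda=\Exp\Big([\Sigma]\Log\sum_\lambda[Y^\lambda]s^\lambda\Big),\]
where $s$ records the degree in $\pi_1(G_\nu)$. The claim follows because \eqref{eq:index} is linear in $(\lambda,1-g)$ and monomial substitutions commute with $\Exp$.
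\end{proof}

\section{Genus zero}\label{sect:genuszero}

In this section the mass is trivial and $\Sigma=\PP^1$. We identify the series \eqref{eq:Zfix} with the monopole formula.

\subsection{The monopole formula}

Write $\Delta(\lambda)=\Delta(\lambda,0)$. Let $p_\lambda(q)$ be the Hilbert series of $\C[\ft]^{W_\lambda}$, where $W_\lambda$ is the stabilizer of $\lambda$. Consider the formal sum
\[\widetilde\sfM=\sum_{\lambda\in\Lambda^+}q^{\Delta(\lambda)}p_\lambda(q)\,e^\lambda.\]
The hyperplanes defined by $\Psi$ cut the dominant chamber into pointed cones. On the relative interior of each cone $\Delta$ is linear and $p_\lambda$ is constant. We call the primitive generators $\omega$ of the one-dimensional cones \defterm{rays}. By admissibility,
\begin{equation}\label{eq:rays}
\theta(\omega)\neq0,\qquad \eta(\omega)\in\{0,\pm1\}\quad\text{for all }\eta\in\Psi.
\end{equation}

Let $D=\prod_\omega(1-q^{\Delta(\omega)}e^\omega)$. Summing over each cone, we see that $D\widetilde\sfM$ is a Laurent polynomial with coefficients in $\Q(q^{1/2})$.

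\begin{defn}
The \defterm{monopole formula} $\sfM(q,t)$ is the rational function obtained by dividing the Laurent polynomial $D\widetilde\sfM$ by $D$ and substituting $e^\lambda\mapsto t^\lambda$.
\end{defn}

This is defined by \eqref{eq:rays}, whether or not the sum converges.

\begin{thm}\label{thm:monopole}
The series $Z^{\mathrm{fix}}(\PP^1)$ is the expansion of $(-q^{1/2})^r\,\sfM(q,t)$.
\end{thm}

We prove this by counting points. For the rest of the section $q$ is the size of a finite field. We take its characteristic large enough that the finitely many quotients, covariants and instability stratifications used below are reductions of those in characteristic zero.

\subsection{Theta series}

Let $F=\Fq(z)$, let $\bA$ be its ring of adeles, and let $\mathbf e$ be an additive character of $\bA/F$ defined by the form $dz$. The measure on an adelic vector space gives volume one to the quotient by the rational points. Take $K^{1/2}=\cO(-\infty)$.

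An element $h\in G(\bA)$ defines a bundle $E_h$. The bundle $N_{E_h}(-\infty)$ corresponds to a lattice, that is, a compact open subgroup of $N(\bA)$. Its volume is $q^\chi$, where $\chi$ is the Euler characteristic of the bundle, and its annihilator corresponds to $N^*_{E_h}(-\infty)$. Let $\Phi_h$ be $q^{-\chi/2}$ times the indicator function of this lattice. Then $\Phi_{h'h}=|\det_Nh'|^{-1/2}\,\Phi_h\circ h'^{-1}$. The theta series
\[\Theta(h)=\sum_{v\in N(F)}\Phi_h(v)\]
is a function on the set $\{E_\lambda\}_{\lambda\in\Lambda^+}$ of isomorphism classes of $G$-bundles.

Let $\mathcal C^+$ be the space of functions on this set whose support is finite in each range $\theta(\deg E)\leq C$. For $\phi\in\mathcal C^+$ put
\[\int\phi=q^{\dim G/2}\sum_E\frac{\phi(E)}{|\Aut E|}\,t^{\deg E}.\]
We have
\[\Theta(E_\lambda)=q^{\frac12\sum_w|w(\lambda)|},\qquad |\Aut E_\lambda|=|G_\lambda(\Fq)|\prod_{\alpha(\lambda)>0}q^{\alpha(\lambda)+1}.\]
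The formula for the order of a general linear group then gives Nakajima's identity \cite{Nak}
\begin{equation}\label{eq:Nakajima}
q^{\dim G/2}\,\frac{\Theta(E_\lambda)}{|\Aut E_\lambda|}=(-q^{1/2})^r q^{\Delta(\lambda)}p_\lambda(q).
\end{equation}

For $\nu\in\Lambda_\Q$ let $\sfP_\nu=\sfU_\nu G_\nu$ be the parabolic with Lie algebra $\g^{\geq0}$. For $x=(v,\xi)\in M^\nu(F)$ define the Fourier coefficient
\[\sfW_{\nu,x}(h)=\sum_{a\in N^{(0,1)}(F)}\int_{N^{\geq1}(\bA)}\Phi_h(v+a+b)\,\mathbf e(\langle\xi,b\rangle)\,db.\]

\begin{lm}\label{lm:Fourier}
The Fourier coefficients have the following properties.
\begin{enumerate}
\item $\sfW_{\nu,x}(ulh)=\sfW_{\nu,l^{-1}x}(h)$ for $u\in\sfU_\nu(F)$ and $l\in G_\nu(F)$.
\item Let $u\in\sfU_\nu(\bA)$ and $l\in G_\nu(\bA)$. Then $\sfW_{\nu,x}(ul)=0$ unless $x$ is a regular section of $M^\nu_{E_l}(-\infty)$. If it is one and $\nu$ is integral, then
\[\sfW_{\nu,x}(ul)=\mathbf e(\langle\xi,u_1v\rangle)\,q^{\frac12\chi(N^{>0}_{E_l}(-\infty))-\frac12\chi(N^{\leq0}_{E_l}(-\infty))},\]
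where $u_1\in\g^1(\bA)$ is the weight one component of $u$.
\item Let $\beta\in\Lambda_\Q$ be sufficiently small, and let $M^\nu_{\beta>0}\subset M^\nu$ be the part of positive $\beta$-weight. For $x\in M^{\nu+\beta}(F)$ we have
\[\sfW_{\nu+\beta,x}=\sum_{y\in M^\nu_{\beta>0}(F)}\sfW_{\nu,x+y}.\]
\end{enumerate}
\end{lm}
\begin{proof}
(1) An element of $\sfU_\nu(F)$ permutes the values of $a$ and changes the weight one component of $b$ by a rational vector. The statement for $l$ follows from the product formula.

(2) The lattice of $E_l$ is graded by $\nu$. Since $u^{-1}(v+a+b)\equiv v$ modulo $N^{>0}$, the integrand vanishes unless $v$ is regular. The function $\Phi_{ul}$ is invariant under translation by a lattice in $N^{\geq1}(\bA)$ whose image in $N^1(\bA)$ is the lattice of $E_l$. So the integral vanishes unless $\xi$ is regular. If $\nu$ is integral, there is no sum over $a$, and the substitution $v+b=u(v+b')$ gives the formula.

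(3) We have $M^\nu_{\beta>0}=N^0_{\beta>0}\oplus(N^1_{\beta<0})^*$. Passing from $\nu$ to $\nu+\beta$ adds $N^0_{\beta>0}$ and $N^1_{\beta<0}$ to the range of summation, and removes $N^1_{\beta<0}$ from the range of integration. So the identity is Poisson summation for $N^1_{\beta<0}$.
\end{proof}

\subsection{Variation of GIT}

Use the standard inner product on $\Lambda_\Q$ to regard $\nu$ as a rational character $\nu^*$ of $G_\nu$, and $\theta$ as a cocharacter. For rational $\delta\geq0$ let $Y_\nu(\delta)\subset M^\nu$ be the $G_\nu$-semistable locus for the character $\nu^*+\delta\theta$. Put
\[I_\delta(h)=\sum_{\nu\in\Lambda_\Q^+}\ \sum_{\gamma\in\sfP_\nu(F)\backslash G(F)}\ \sum_{x\in Y_\nu(\delta)(F)}\sfW_{\nu,x}(\gamma h).\]

We will use the following form of the Hesselink stratification \cite{Hos}. Let $V$ be a representation of a reductive group $L$ and $\eta$ a rational character. Then $V$ is the disjoint union, over dominant rational cocharacters $\beta$, of the strata
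\begin{equation}\label{eq:Hesselink}
L\times^{\sfP_\beta}\big(V_{\beta=0}^{ss}\times V_{\beta>0}\big),
\end{equation}
where semistability is for $L_\beta$ and the character $\eta+\beta^*$. Finitely many strata are nonempty. For a point $x$ in the stratum of $\beta$, the norm $|\beta|$ is the maximum of $0$ and the numbers $-\eta(\beta')/|\beta'|$, over nonzero cocharacters $\beta'$ of $L$ for which $x$ has a limit.

\begin{prop}\label{prop:wallcrossing}
For each $h$ the sum $I_\delta(h)$ is finite, and $I_\delta=\Theta$.
\end{prop}
\begin{proof}
\emph{Finiteness.} Suppose $Y_\nu(\delta)\neq\varnothing$. Then
\begin{equation}\label{eq:cone}
\nu^*+\delta\theta=\sum_{w(\nu)=0}a_w\,w-\sum_{w(\nu)=1}a_w\,w,\qquad a_w\geq0.
\end{equation}
So $\nu$ is the point closest to $-\delta\theta$ on an affine subspace $A$ cut out by equations of the form $w=0$ and $w=1$. There are finitely many such $A$, and
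\begin{equation}\label{eq:nuA}
\nu=\nu_A(\delta)=\nu_A(0)+\delta\beta_A,
\end{equation}
where $\beta_A$ is the orthogonal projection of $-\theta$ to the direction of $A$.

The cosets $\gamma$ are the reductions of $E_h$ to $\sfP_\nu$. Suppose the term indexed by $(\gamma,x)$ is nonzero. By Lemma \ref{lm:Fourier}(2), $x$ is a regular section for the associated graded bundle, so there are finitely many $x$ for each $\gamma$. One of finitely many homogeneous semi-invariants is nonzero on $x$. This bounds from below the value of $\nu^*+\delta\theta$ on the degree of the graded bundle. Up to a constant, that value is a combination with positive coefficients of the degrees of the subbundles forming the reduction. These degrees are bounded above, so there are finitely many $\gamma$.

\emph{The case $\delta=0$.} Pairing \eqref{eq:cone} with $\nu$ gives $|\nu|^2\leq0$. So $\nu=0$ and $Y_0(0)=N$, and hence $I_0=\Theta$.

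\emph{Wall-crossing.} By \eqref{eq:nuA} and the Hilbert--Mumford criterion, $I_\delta$ depends only on the signs of finitely many affine functions of $\delta$ with rational coefficients. So it suffices to prove $I_\delta=I_{\delta_0}$ for fixed $\delta_0$ and $\delta=\delta_0+\varepsilon$, with $\varepsilon$ small of either sign.

Fix a dominant $\nu$ of the form $\nu_A(\delta_0)$. Apply \eqref{eq:Hesselink} to $L=G_\nu$, $V=M^\nu$ and $\eta=\nu^*+\delta\theta$. For each point of $V$, the norm $|\beta|$ differs from its value at $\varepsilon=0$ by at most $|\varepsilon\theta|$. At $\varepsilon=0$ it takes finitely many values. So $Y_\nu(\delta_0)$ is the union of the strata with $|\beta|\leq|\varepsilon\theta|$.

For such $\beta$ we have $V^{ss}_{\beta=0}=Y_{\nu+\beta}(\delta)$, and $\sfP_{\nu+\beta}$ is the preimage in $\sfP_\nu$ of the parabolic of $G_\nu$ defined by $\beta$. By Lemma \ref{lm:Fourier}(1) and (3), the term of $I_{\delta_0}$ indexed by $\nu$ is the sum of the terms of $I_\delta$ indexed by these $\nu+\beta$. Every term of $I_\delta$ occurs exactly once, because $|\nu_A(\delta)-\nu_A(\delta_0)|\leq|\varepsilon\theta|$.
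\end{proof}

Take $\delta\gg0$, and let $\Theta^\st$ be the sum of the terms of $I_\delta$ with $\beta_A=0$. For these terms $\theta$ lies in the span of the equations of $A$. By admissibility $A$ is then a single integral point $\nu$, and $Y_\nu(\delta)$ is the $\theta$-semistable locus of $M^\nu$. Conversely, every dominant $\nu$ for which $M^\nu$ has a $\theta$-semistable point occurs in this way.

\begin{lm}\label{lm:stable}
The function $\Theta^\st$ lies in $\mathcal C^+$, and
\[\int\Theta^\st=\sum_{\nu\in\Lambda^+}\sum_\lambda q^{\iota_\nu(\lambda)/2}\,|Q_\nu^\lambda(\Fq)|\,t^\lambda.\]
\end{lm}
\begin{proof}
A bundle in the support of $\Theta^\st$ has a filtration whose associated graded carries a generically semistable section. So the first claim follows from Lemma \ref{lm:bounded}.

Unfolding the sum over $\gamma$ turns the integral into a sum over $\sfP_\nu$-bundles. Those with a given graded bundle $E$ have total mass $q^{-\chi(\g_E^{>0})}/|\Aut E|$, and summing over them averages over $\sfU_\nu(F)\backslash\sfU_\nu(\bA)$. For $x\in M^\nu$ the only possibly nonzero component of $\mu(x)$ is the functional $u_1\mapsto\langle\xi,u_1v\rangle$ on $\g^1$. By Lemma \ref{lm:Fourier}(2), the average therefore imposes $\mu(x)=0$. Since $\dim G=\chi(\g_E)$, the powers of $q$ combine to give $q^{\iota_\nu(\lambda)/2}$.
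\end{proof}

\subsection{Hecke operators}

Let $\mathsf H\cong\C[\Lambda]^W$ be the spherical Hecke algebra at $z=0$. Call a function on bundles \defterm{torsion} if a nonzero element of $\mathsf H$ kills it. Since $\mathsf H$ is a domain, the torsion functions form a vector space.

\begin{lm}\label{lm:torsion}
The function $\Theta-\Theta^\st$ is torsion. The only torsion function in $\mathcal C^+$ is zero.
\end{lm}
\begin{proof}
Consider a term of $I_\delta$, $\delta\gg0$, with $\beta_A\neq0$. Let $\beta$ be a positive integral multiple of $\beta_A$ lying in $\Lambda$. By \eqref{eq:nuA}, the weights with $w(\beta)>0$ have $w(\nu)>1$, and those with $w(\beta)<0$ have $w(\nu)<0$. So $\sfW_{\nu,x}(h)$ is obtained by restricting $\Phi_h$ to $N_{\beta\geq0}(\bA)$, integrating over $N_{\beta>0}(\bA)$, and applying a fixed functional.

It follows that $\sfW_{\nu,x}$ is left invariant under $\sfU_\beta(\bA)$. It also follows that $\sfW_{\nu,x}(\beta(s)h)=|s|^c\,\sfW_{\nu,x}(h)$ for ideles $s$, with $c$ independent of $x$. On left $\sfU_\beta(\bA)$-invariant functions $\mathsf H$ acts through the Satake homomorphism to the Hecke algebra $\C[\Lambda]^{W_\beta}$ of $G_\beta$. In that algebra $e^\beta$ acts on our functions by a scalar $c'$. Thus the product of $e^{\beta'}-c'$ over $\beta'\in W\beta$ kills them. Hecke operators commute with the sums over $\gamma$ and $x$, so Proposition \ref{prop:wallcrossing} gives the first claim.

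The finitely supported functions form a free $\mathsf H$-module on the delta function of the trivial bundle. Indeed, the modifications of type $\lambda$ of the trivial bundle include $E_\lambda$, and all are of the form $E_{\lambda'}$ with $\lambda'\leq\lambda$. The module is graded by $\theta(\deg E)$. The second claim follows by taking terms of lowest degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monopole}]
Let $n_\lambda$ be $q^{\dim G/2}$ times the mass of the bundles of degree $\lambda\in\Lambda$ for the Borel subgroup. It is a constant multiple of $q^{-\sum_{\alpha>0}\alpha(\lambda)}$. For a formal sum $a=\sum a_\lambda e^\lambda$, let $\Eis(a)(E)$ be the sum of $a_\lambda/n_\lambda$ over the Borel reductions of $E$, where $\lambda$ is the degree of the reduction. We only use this when the sum is finite for every $E$.

We have $\int\Eis(e^\lambda)=t^\lambda$. For dominant $\lambda$ every Borel bundle of degree $\lambda$ splits, so $\Eis(e^\lambda)$ is supported at $E_\lambda$. By \eqref{eq:Nakajima},
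\[\Theta=(-q^{1/2})^r\Eis(\widetilde\sfM).\]

Let $\widetilde\sfM^+$ be the expansion of the rational function $(D\widetilde\sfM)/D$ in the direction of increasing $\theta$, which exists by \eqref{eq:rays}. Then $\Eis(\widetilde\sfM^+)\in\mathcal C^+$ and $D(\widetilde\sfM-\widetilde\sfM^+)=0$. Hecke operators act on Eisenstein series by multiplying $a$, through the Satake embedding $\mathsf H\to\C[\Lambda]$. The ring $\C[\Lambda]$ is finite over $\mathsf H$, so $D$ divides a nonzero element of $\mathsf H$. Hence $\Eis(\widetilde\sfM-\widetilde\sfM^+)$ is torsion. Both parts of Lemma \ref{lm:torsion} now give
\[\Theta^\st=(-q^{1/2})^r\Eis(\widetilde\sfM^+).\]
Integrating and using Lemma \ref{lm:stable}, we obtain the theorem with classes replaced by numbers of points.

Fix $d\in\pi_1(G)$. The parity of $\iota_\nu(\lambda)$ depends only on $d$. So, up to a power of $q^{1/2}$, the coefficient of $t^d$ counts the points of a disjoint union of products of the $Q^\lambda_\nu$ with affine spaces. This count is a rational function of $q$ for all finite fields of large characteristic, hence a polynomial. By Katz's theorem \cite{Kat}, the Hodge--Deligne polynomial is the same polynomial in $uv$.

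Finally, by Proposition \ref{prop:localization} with trivial mass, the coefficient of $t^d$ in $Z^{\mathrm{fix}}(\PP^1)$ is the class of a pure complex. Its Hodge types are all of the form $(a,a)$, so it is Tate and its class is given by the point count.
\end{proof}

\section{Coulomb branches}\label{sect:Coulomb}

In this section we again allow any mass. We show that the monopole formulas $\sfM_\sigma$ of the theories $(G_\sigma,N_\sigma,\theta)$ are the local characters of the Coulomb branch.

\subsection{Recollections}

Let $\widetilde{\mathcal A}$ be the Coulomb branch algebra of $(G\times\Gm,N)$ \cite{BFN}, and let $s\in\widetilde{\mathcal A}$ be the equivariant parameter of $\Gm$. The quotient $\widetilde{\mathcal A}/(s)$ is graded by $k\in\pi_1(\Gm)$. Let $R=\bigoplus_{k\geq0}R_k$ be its nonnegative part. The Coulomb branch is $\Spec R_0$, and its partial resolution is
\[X^!=\Proj R\]
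\cite[Section 3(ix)]{BFN}. The algebra $R$ has two further gradings, by $\pi_1(G)$ and by the $R$-charge in $\frac12\Z$. They define an action of a torus $\bT^!$. We record a function of degree $d$ and $R$-charge $\delta$ by the monomial $t^dq^\delta$. The character $\theta$ defines a cocharacter of $\bT^!$.

We use two facts. The first is \cite[Theorem 4.1, Propositions 6.2 and 6.8]{BFN}. The algebra $R$ has an increasing filtration by the height $\sum_{\alpha>0}\alpha(\lambda)\geq 0$, whose associated graded algebra
\[\gr R=\bigoplus_{\lambda\in\Lambda^+,\ k\geq0}\C[\ft]^{W_\lambda}\,\sfr_{\lambda,k}\]
is finitely generated. Linear functions on $\ft$ have $R$-charge $1$, and $\sfr_{\lambda,k}$ has weight $t^\lambda q^{\Delta(\lambda,k)}$. Polynomial coefficients multiply in the usual way, and
\begin{equation}\label{eq:product}
\sfr_{\lambda,k}\,\sfr_{\lambda',k'}=\prod_{w(\lambda,k)w(\lambda',k')<0}(w|_{\ft})^{\min(|w(\lambda,k)|,|w(\lambda',k')|)}\ \sfr_{\lambda+\lambda',k+k'}.
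\end{equation}

The second fact is that the smooth locus of $\Spec\widetilde{\mathcal A}$ is symplectic of dimension $2r+2$. The symplectic form has weight $q$, and $s$ is the moment map for the grading by $k$ \cite[Section 3(vii), Proposition 6.15]{BFN}.

Finally, let a torus act with finitely many fixed points on a scheme $V$ of finite type. By the localization theorem \cite{Tho}, the class of an equivariant coherent sheaf can be written uniquely as
\[[\mathcal F]=\sum_x\chi_x(\mathcal F)[\cO_x]\]
over the fraction field of the representation ring. We call $\chi_x(\mathcal F)$ the \defterm{local character} and put $\chi(V,\mathcal F)=\sum_x\chi_x(\mathcal F)$. For a line bundle at a smooth point, $\chi_x(\mathcal F)=\mathcal F|_x/\prod(1-a)$, where $a$ runs over the cotangent weights. If $V$ is projective over a cone contracted by the torus, then $\chi(V,\mathcal F)$ is the character of $\R\Gamma(V,\mathcal F)$.

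\subsection{Degeneration}

\begin{lm}\label{lm:generators}
The algebra $\gr R_0$ is generated by $\C[\ft]^W$ and the subspaces $\C[\ft]^{W_\omega}\sfr_{\omega,0}$, where $\omega$ runs over the rays.
\end{lm}
\begin{proof}
Let $\lambda\neq0$ be dominant, and let $\omega$ be a ray of the smallest cone containing it. By \eqref{eq:rays}, $\lambda-\omega$ lies in the same closed cone. So $\lambda=\sum\omega_i$ is a sum of rays of that cone, and $\sfr_{\lambda,0}=\prod\sfr_{\omega_i,0}$ by \eqref{eq:product}.

The group $W_\lambda=\bigcap W_{\omega_i}$ is a Young subgroup, and each break between its blocks is a break for some $\omega_i$. So the power sums in the variables of each block are linear combinations of elements of the algebras $\C[\ft]^{W_{\omega_i}}$. Hence these algebras generate $\C[\ft]^{W_\lambda}$.
\end{proof}

\begin{lm}\label{lm:charts}
The sections $\sfr_{\sigma,1}$, for dominant vertices $\sigma$, have no common zero on $\Proj\gr R$. The $\bT^!$-fixed subscheme of $\Proj\gr R$ consists of one reduced point for each such $\sigma$, and the local character of $\cO(k)$ there is $\sfL_\sigma^k\,S_\sigma\sfM_\sigma$.
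\end{lm}
\begin{proof}
The weights and roots cut $\Lambda_\R^+\times\R_{\geq0}$ into pointed cones. By admissibility, their edges with $k>0$ are generated by the vectors $(\sigma,1)$. So, by \eqref{eq:product}, a power of any element of $\C[\ft]^{W_\lambda}\sfr_{\lambda,k}$ with $k>0$ is divisible by some $\sfr_{\sigma,1}$. This proves the first claim.

The coordinate ring $A$ of the chart $\sfr_{\sigma,1}\neq0$ is the direct sum, over $G_\sigma$-dominant $\lambda$, of the spaces
\[\C[\ft]^{W_\sigma\cap W_\lambda}\,\sfr_{\lambda+k\sigma,k}/\sfr_{\sigma,1}^k,\qquad k\gg0.\]
For large $k$ only the weights of $N_\sigma$ occur in \eqref{eq:product}. So $A$ is the algebra $\gr R_0$ of the theory $(G_\sigma,N_\sigma,\theta)$. Let $\Delta_\sigma$ be the function $\Delta$ of that theory. For large $k$,
\[\Delta(\lambda+k\sigma,k)-k\Delta(\sigma,1)=\Delta_\sigma(\lambda)+\ell_\sigma(\lambda,0),\]
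so the weights in $A$ are obtained by the substitution $S_\sigma$.

By Lemma \ref{lm:generators} and \eqref{eq:rays}, $A$ has finitely many homogeneous generators whose $\bT^!$-weights $a_j$ are all nontrivial. So the fixed subscheme of the chart is one reduced point. The other sections $\sfr_{\sigma',1}$ vanish there.

The Koszul complex on the generators has finite-dimensional homology, and the class of this homology is $\prod(1-a_j)[A]$. For the finer grading by $\Lambda\times\frac12\Z$, the graded pieces of $A$ are finite-dimensional. Its Hilbert series is $\widetilde\sfM_\sigma$, with the $R$-charge shifted by $\ell_\sigma$. Computing the character of the Koszul homology in this grading gives $\chi_\sigma(\cO)=S_\sigma\sfM_\sigma$. Lastly, $\cO(1)$ is generated on the chart by $\sfr_{\sigma,1}$, which has weight $\sfL_\sigma$.
\end{proof}

\begin{prop}\label{prop:Coulomb}
The sheaf $\cO(1)$ on $X^!$ is invertible and generated by $R_1$. There is an injection $x\mapsto\sigma(x)$ from the $\bT^!$-fixed points of $X^!$ to the dominant vertices such that
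\[\sfL_\sigma^k\,S_\sigma\sfM_\sigma=\begin{cases}\chi_x(\cO(k))&\text{if }\sigma=\sigma(x),\\0&\text{if $\sigma$ is not in the image.}\end{cases}\]
Every connected component of the $\theta$-fixed locus contains a $\bT^!$-fixed point.
\end{prop}
\begin{proof}
The Rees algebra of the filtration defines a flat family $\cX\to\Spec\C[\hbar]$, with fiber $\Proj\gr R$ at $0$ and fiber $X^!$ at $1$. The torus $\bT^!$ acts fiberwise, and the height grading gives a commuting $\Gm$-action which scales $\hbar$. The first claim follows from Lemma \ref{lm:charts} and the graded Nakayama lemma.

By Lemma \ref{lm:generators}, $\C[\ft]^W$ surjects onto the quotient of $\gr R_0$ by the ideal generated by elements of nonzero $\theta$-degree. By Nakayama again, $\cX^\theta$ is proper over $\Spec\C[\ft]^W[\hbar]$. The $R$-charge contracts $\ft/W$ to the origin, so the last claim follows from Borel's fixed point theorem.

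It also follows that $\cX^{\bT^!}$ is proper over $\Spec\C[\hbar]$. It is $\Gm$-equivariant, and its special fiber is the reduced finite set of Lemma \ref{lm:charts}. So it is finite over $\Spec\C[\hbar]$, with one connected component for each $\sigma$, isomorphic to $\Spec\C[\hbar]$ or to some $\Spec\C[\hbar]/\hbar^j$. Components of the first kind define the injection.

Apply the localization theorem to $\cO_\cX(k)$. Its class is a combination of the classes of the sections just found and of points over $\hbar=0$. The points restrict to zero in the $K$-theory of both fibers. Restricting to $\hbar=0$ and $\hbar=1$ and using Lemma \ref{lm:charts} gives the formula.
\end{proof}

\begin{lm}\label{lm:symplectic}
If $X^!$ is smooth, it has dimension $2r$ and carries a symplectic form of weight $q$.
\end{lm}
\begin{proof}
Since $\cO(1)$ is generated by $R_1$, the semistable part of the divisor $\{s=0\}\subset\Spec\widetilde{\mathcal A}$ is a $\Gm$-torsor over $X^!$. So this part is smooth, and $\Spec\widetilde{\mathcal A}$ is smooth along it. Thus $X^!$ is the Hamiltonian reduction of a symplectic manifold by a free action.
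\end{proof}

\section{Mirror symmetry}\label{sect:mirror}

In this section we compare the two sides.

\subsection{The sphere}

\begin{thm}\label{thm:sphere}
For every admissible theory and every $k\in\Z$, the space of states $\cH(\PP^1,\cO(k))$ is pure and Tate. Its partition function is the expansion of
\[(-q^{1/2})^r\chi(X^!,\cO(k)).\]
\end{thm}
\begin{proof}
Substitute Theorem \ref{thm:monopole} for each vertex into Proposition \ref{prop:localization}, and apply Proposition \ref{prop:Coulomb}.
\end{proof}

For trivial mass and a conical Coulomb branch, $\chi(X^!,\cO)$ is the Hilbert series of the Coulomb branch.

\subsection{Arbitrary genus}

Let $X^!_+\subset X^!$ be the common zero locus of the elements of $R_0$ of negative $\theta$-degree. For an equivariant sheaf $\mathcal F$, write $\rH^i_{X^!_+}(X^!,\mathcal F)_{d,\delta}$ for the part of local cohomology of weight $t^dq^\delta$. Write $\cH_d^{a,b}$ for the part of $\cH_d\otimes\C$ of Hodge type $(a,b)$.

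\begin{thm}\label{thm:main}
Consider an admissible theory with isolated vacua for which $X^!$ is smooth. Let $\Sigma$ have genus $g$ and let $\cL$ have degree $k$.
\begin{enumerate}
\item The $\theta$-fixed points of $X^!$ are in bijection with the $m$-fixed points of $X$. The cotangent weights at such a point $x$ are $q^{1/2}b_{x,i}^{\pm1}$, $1\leq i\leq r$, for monomials $b_{x,i}$ of positive $\theta$-degree.
\item The space of states $\cH(\Sigma,\cL)$ is pure. Its rational Hodge structure is determined by
\begin{equation}\label{eq:main}
Z(\Sigma,\cL)=\sum_x\cO(k)|_x\prod_{i=1}^r\ \sum_{n\geq0}q^{-n/2}\,[\Sym^n\Sigma]\,b_{x,i}^{\,n+1-g}.
\end{equation}
\item The local cohomology of $\wedge^\bullet((\Omega^1)^{\oplus g})\otimes\cO(k)$ along $X^!_+$ is concentrated in degree $r$, and
\[\cH_d^{a,b}\cong\rH^r_{X^!_+}\big(X^!,\wedge^{j}((\Omega^1)^{\oplus g})\otimes\cO(k)\big)_{d,\delta},\qquad j=a-b+rg,\quad \delta=a+\frac{r(g-1)}2.\]
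\end{enumerate}
\end{thm}
\begin{proof}
(1) By Theorem \ref{thm:monopole}, the series $S_\sigma Z_\sigma(\PP^1)$ is the expansion of $(-q^{1/2})^rS_\sigma\sfM_\sigma$. It is zero if $X_\sigma$ is empty. If $X_\sigma$ is a point, its part of lowest $\theta$-degree is a monomial, by Proposition \ref{prop:Euler}. The local character of $\cO$ at a smooth point is nonzero. So, by Proposition \ref{prop:Coulomb}, the map $x\mapsto\sigma(x)$ is a bijection from the $\bT^!$-fixed points to the vertices with $X_\sigma\neq\varnothing$, that is, to $X^m$. For $\sigma=\sigma(x)$ we have
\begin{equation}\label{eq:local}
\cO(1)|_x=\sfL_\sigma,\qquad S_\sigma Z_\sigma(\PP^1)\prod_a(1-a)=(-q^{1/2})^r,
\end{equation}
where $a$ runs over the cotangent weights at $x$.

Compare the parts of lowest $\theta$-degree in \eqref{eq:local}. The product of $1-a$ over the weights of $\theta$-degree zero must be a unit in the ring of Laurent polynomials, so there are no such weights. Thus $x$ is isolated in the $\theta$-fixed locus. By Proposition \ref{prop:Coulomb} there are no other $\theta$-fixed points. By Lemma \ref{lm:symplectic} the cotangent weights come in pairs with product $q$.

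(2) Fix $x$ and $\sigma=\sigma(x)$, and write $b_i=b_{x,i}$. Proposition \ref{prop:Euler} and \eqref{eq:local} give
\[S_\sigma c_\sigma\cdot\Exp\big((1+q)S_\sigma V_\sigma\big)=\prod_{i=1}^r\frac{b_i}{(1-q^{1/2}b_i)(1-q^{-1/2}b_i)}.\]
Since $1+q$ is not a zero divisor, $S_\sigma c_\sigma=\prod b_i$ and $S_\sigma V_\sigma=q^{-1/2}\sum b_i$. Now apply Propositions \ref{prop:Euler} and \ref{prop:localization} to $\Sigma$.

(3) The morphism $X^!\to\Spec R_0$ is projective. So $X^!_+$ has a filtration by closed subsets whose strata are the Bia\l ynicki-Birula cells of the points $x$. The cell of $x$ is an affine space of dimension $r$ with coordinates of weights $q^{1/2}b_i$. Its normal bundle $\mathcal N$ has weights $q^{-1/2}b_i$ at $x$.

The local cohomology of an equivariant vector bundle $\mathcal E$ along a cell is concentrated in degree $r$. It is filtered by the spaces of sections of $\mathcal E\otimes\det\mathcal N\otimes\Sym^n\mathcal N$ over the cell. Hence the local cohomology along $X^!_+$ is also concentrated in degree $r$, and its character is
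\[\sum_x\mathcal E|_x\prod_{i=1}^r\frac{q^{-1/2}b_i}{(1-q^{1/2}b_i)(1-q^{-1/2}b_i)}.\]

Record the Hodge type $(a,b)$ by $u^av^b$, and put $q=uv$ and $y=(u/v)^{1/2}$. The stated matching of degrees reads
\[u^av^b=q^{r/2}y^{-rg}\,(yq^{-1/2})^j\,q^\delta.\]
We have
\[\sum_j(yq^{-1/2})^j\wedge^j((\Omega^1)^{\oplus g})|_x=\prod_i(1+yb_i)^g(1+yb_i^{-1})^g.\]
So the generating series of the right-hand sides in (3) is
\[\sum_x\cO(k)|_x\prod_{i=1}^r\frac{b_i^{1-g}(1+yb_i)^g(1+y^{-1}b_i)^g}{(1-q^{1/2}b_i)(1-q^{-1/2}b_i)}.\]
By purity and Macdonald's formula $\rH^\bullet(\Sym^n\Sigma)=\Sym^n\rH^\bullet(\Sigma)$, this is also the generating series of the Hodge numbers in \eqref{eq:main}.
\end{proof}

\begin{cor}
Under the assumptions of Theorem \ref{thm:main}, the Hodge numbers of $\cH(\Sigma,\cL)$ depend on $(\Sigma,K^{1/2},\cL)$ only through $g$ and $k$. Their generating series is the expansion of a rational function, which is the same for all $\theta$ satisfying the assumptions.
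\end{cor}
\begin{proof}
The variety $X^!$ and its $\bT^!$-fixed points do not depend on $\theta$. Each factor in the last formula of the preceding proof is invariant under $b_i\mapsto b_i^{-1}$.
\end{proof}

\begin{remark}
If the vacua are isolated but $X^!$ is singular, the space of states is still determined in every genus. Indeed, Proposition \ref{prop:Euler} and Theorem \ref{thm:monopole} give $c_\sigma\Exp((1+q)V_\sigma)=(-q^{1/2})^r\sfM_\sigma$, which determines $c_\sigma$ and $V_\sigma$.
\end{remark}

\begin{example}\label{ex:ADHM}
Let $G=\mathrm{GL}_n$, $N=\mathfrak{gl}_n\oplus\C^n$ and $\theta=\det$, and let $m$ scale $\mathfrak{gl}_n$. Then $\QM$ is the space of stable pairs of degree $n$ on the Calabi--Yau threefold $\mathrm{Tot}(K^{1/2}\otimes(\cL\oplus\cL^{-1}))$. The fixed points of $X^!=\mathrm{Hilb}^n(\C^2)$ are the partitions of $n$. A box with arm $a$ and leg $l$ contributes the monomial $b=q^{(a-l)/2}t^{a+l+1}$ to \eqref{eq:main}. So the vanishing cycle cohomology of the attracting locus of stable pairs is computed by differential forms on $\mathrm{Hilb}^n(\C^2)$. The $K$-theoretic stable pair invariants of local curves were computed in \cite{Mon}.
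\end{example}

\begin{thebibliography}{BBDJS15}
\bibitem[BBDJS15]{BBDJS} C. Brav, V. Bussi, D. Dupont, D. Joyce, B. Szendr\H{o}i, \emph{Symmetries and stabilization for sheaves of vanishing cycles}, J. Singul. 11 (2015).
\bibitem[BBS13]{BBS} K. Behrend, J. Bryan, B. Szendr\H{o}i, \emph{Motivic degree zero Donaldson--Thomas invariants}, Invent. Math. 192 (2013).
\bibitem[BFK22]{BFK} M. Bullimore, A. Ferrari, H. Kim, \emph{Supersymmetric ground states of 3d $\mathcal N=4$ gauge theories on a Riemann surface}, SciPost Phys. 12 (2022).
\bibitem[BFN18]{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem[BFN19]{BFNring} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Ring objects in the equivariant derived Satake category from Coulomb branches}, Adv. Theor. Math. Phys. 23 (2019).
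\bibitem[BFN21]{BFNline} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Line bundles on Coulomb branches}, Adv. Theor. Math. Phys. 25 (2021).
\bibitem[Bra03]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).
\bibitem[BT26]{BT} T. M. Botta, S. Tamagni, \emph{Quasimap critical cohomology, Coulomb branches, and quantum groups}, arXiv:2608.29400.
\bibitem[CHZ14]{CHZ} S. Cremonesi, A. Hanany, A. Zaffaroni, \emph{Monopole operators and Hilbert series of Coulomb branches of 3d $\mathcal N=4$ gauge theories}, JHEP 01 (2014).
\bibitem[CK16]{CK} C. Closset, H. Kim, \emph{Comments on twisted indices in 3d supersymmetric gauge theories}, JHEP 08 (2016).
\bibitem[CKM14]{CKM} I. Ciocan-Fontanine, B. Kim, D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).
\bibitem[Cra01]{CB} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).
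\bibitem[DS20]{DS} H. Dinkins, A. Smirnov, \emph{Characters of tangent spaces at torus fixed points and 3d-mirror symmetry}, Lett. Math. Phys. 110 (2020).
\bibitem[Gai19]{Gai} D. Gaiotto, \emph{Twisted compactifications of 3d $\mathcal N=4$ theories and conformal blocks}, JHEP 02 (2019).
\bibitem[GLM06]{GLM} S. Gusein-Zade, I. Luengo, A. Melle-Hern\'andez, \emph{Power structure over the Grothendieck ring of varieties and generating series of Hilbert schemes of points}, Michigan Math. J. 54 (2006).
\bibitem[HKW23]{HKW} J. Hilburn, J. Kamnitzer, A. Weekes, \emph{BFN Springer theory}, Comm. Math. Phys. 402 (2023).
\bibitem[Hos14]{Hos} V. Hoskins, \emph{Stratifications associated to reductive group actions on affine spaces}, Q. J. Math. 65 (2014).
\bibitem[Ich01]{Ich} A. Ichino, \emph{On the regularized Siegel--Weil formula}, J. Reine Angew. Math. 539 (2001).
\bibitem[IS96]{IS} K. Intriligator, N. Seiberg, \emph{Mirror symmetry in three dimensional gauge theories}, Phys. Lett. B 387 (1996).
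\bibitem[Kat08]{Kat} N. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008).
\bibitem[Kim16]{Kim} B. Kim, \emph{Stable quasimaps to holomorphic symplectic quotients}, Adv. Stud. Pure Math. 71 (2016).
\bibitem[Kin22]{Kin} T. Kinjo, \emph{Dimensional reduction in cohomological Donaldson--Thomas theory}, Compos. Math. 158 (2022).
\bibitem[KR94]{KR} S. Kudla, S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
\bibitem[Mon25]{Mon} S. Monavari, \emph{The refined local Donaldson--Thomas theory of curves}, preprint (2025).
\bibitem[MSY20]{MSY} M. McBreen, A. Sheshmani, S.-T. Yau, \emph{Twisted quasimaps and symplectic duality for hypertoric spaces}, preprint (2020).
\bibitem[Nak16]{Nak} H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, I}, Adv. Theor. Math. Phys. 20 (2016).
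\bibitem[NT17]{NT} H. Nakajima, Y. Takayama, \emph{Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type $A$}, Selecta Math. 23 (2017).
\bibitem[Ric19]{Ric} T. Richarz, \emph{Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).
\bibitem[RW97]{RW} L. Rozansky, E. Witten, \emph{Hyper-K\"ahler geometry and invariants of three-manifolds}, Selecta Math. 3 (1997).
\bibitem[SW23]{SW} P. Safronov, B. R. Williams, \emph{Batalin--Vilkovisky quantization and supersymmetric twists}, Comm. Math. Phys. 402 (2023), arXiv:2107.07218.
\bibitem[Tho92]{Tho} R. W. Thomason, \emph{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).
\bibitem[Tub24]{Tub} S. Tubach, \emph{Mixed Hodge modules on stacks}, preprint (2024).
\end{thebibliography}

\end{document}
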